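# Minimax-optimal estimation under Huber contamination in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Depth-based estimators attain the minimax rate $\epsilon+\sqrt{D/n}$ for a $D$-dimensional parameter under Huber contamination, but no efficient way to compute them is known. We attain this rate in polynomial time in every model that can be simulated and satisfies three regularity conditions. The bound has no logarithmic factors, and the algorithm need not know $\epsilon$. In particular, an arbitrary Gaussian on $\mathbb R^d$ can be learned to total variation error $O(\epsilon)$ from $O(d^2/\epsilon^2)$ samples in time $\mathrm{poly}(d/\epsilon)$. This resolves an open problem of Diakonikolas, Kamath, Kane, Li, Moitra and Stewart (2018). We also obtain the minimax rate in polynomial time for multivariate regression with known design covariance, logistic regression, and Ising models under Dobrushin's condition.

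## 1. Introduction

We observe $n$ points. A fixed number $n_1\ge(1-\epsilon)n$ of them, the *inliers*, are i.i.d. from an unknown law $P$. An adversary inspects the inliers, adds the remaining points, and shuffles the sample. For $\delta\in(0,1/2)$ put
$$r(D)=\epsilon+\sqrt{\frac{D+\log(2/\delta)}{n}} .$$
Our results also hold in Huber's i.i.d. model $(1-\epsilon)P+\epsilon Q$ [Hub64]. To see this, condition on the fraction of outliers, which is at most $\epsilon+\sqrt{\log(1/\delta)/2n}$ with probability $1-\delta$.

### 1.1 Best previous results

Gao [Gao20] proved that maximizing multivariate regression depth estimates a $p\times m$ regression matrix at the minimax rate $\epsilon+\sqrt{pm/n}$. He left computation open. Adversarial-network variants of depth [GLYZ19] also attain minimax rates, but have no polynomial-time guarantee.

Efficient high-dimensional algorithms begin with [DKK+16, LRV16]. To my knowledge, the best guarantees are the following.

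* **Identity covariance.** For the mean of $N(\mu,I_d)$, and for regression with scalar response and $N(0,I_d)$ design, error $O(\epsilon)$ is achievable with $(d/\epsilon^2)\,\mathrm{polylog}(d/\epsilon)$ samples [DKPP23].
* **General Gaussians.** Polynomial-time algorithms achieve total variation error $O(\epsilon\log(1/\epsilon))$ [DKK+16]. Error $O(\epsilon)$ is achieved in [DKK+18], in time $\mathrm{poly}(n,(1/\epsilon)^{O(\log^4(1/\epsilon))})$. That paper poses polynomial time as an open problem that "seems to require fundamentally new ideas".
* **Exponential families and Ising models.** The best efficient error is $O(\epsilon\log(1/\epsilon))$, for sub-exponential sufficient statistics [DKSS21].

The $\epsilon\log(1/\epsilon)$ bounds also allow the adversary to delete inliers. In that stronger model, efficient statistical query (SQ) algorithms cannot achieve error $O(\epsilon)$, even for a Gaussian mean [DKS17].

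### 1.2 New results

We write $|\cdot|$ for the Euclidean or Frobenius norm, $\|\cdot\|$ for the operator norm, and $Pf=\int f\,dP$. The Hellinger distance is $H(P,Q)=\|\sqrt{dP}-\sqrt{dQ}\|_2$, so $\mathrm{TV}\le H\le\sqrt2$. Running time counts real arithmetic operations, eigendecompositions and random draws. None of the algorithms is given $\epsilon$ or $\delta$.

**Definition.** Let $\Theta\subset\mathbb R^D$ be closed and convex, and let $K\ge1$. Let $T$ be an $\mathbb R^D$-valued statistic, with mean $\bar T(\theta)=P_\theta T$. The model $(P_\theta)_{\theta\in\Theta}$ is *$K$-regular* if, for all $\theta,\theta'\in\Theta$ and all unit vectors $u$:

* **(R1)** $H(P_\theta,P_{\theta'})\le K|\theta-\theta'|$;
* **(R2)** $P_\theta\langle u,T-\bar T(\theta)\rangle^6\le K^6$;
* **(R3)** $\langle \bar T(\theta)-\bar T(\theta'),\theta-\theta'\rangle\ge|\theta-\theta'|^2/K$.

**Theorem 1 (regular models).** Consider a $K$-regular model. Suppose that in polynomial time one can evaluate $T$, sample from $P_\theta$, and find a point of $\Theta$ within $1/n$ of the projection of a given vector onto $\Theta$. Let $P=P_{\theta^*}$, and suppose we are given $\theta_0\in\Theta$ and $R\ge1$ with $|\theta_0-\theta^*|\le R$. If $r(D)\le c_K$, then an algorithm running in time $\mathrm{poly}(n,K,\log R)$ outputs $\hat\theta\in\Theta$ such that, with probability at least $1-\delta$,
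$$|\hat\theta-\theta^*|\le C_K\,r(D).$$
The constants $C_K$ and $1/c_K$ are polynomial in $K$.

**Theorem 2 (Gaussians).** There are absolute constants $c,C$ with the following property. Let $P=N(\mu,\Sigma)$ on $\mathbb R^d$, with $\mu$ and $\Sigma\succ0$ arbitrary and unknown. If $r(d^2)\le c$, then a $\mathrm{poly}(n)$-time algorithm outputs $\hat\mu,\hat\Sigma$ such that, with probability at least $1-\delta$,
$$|\Sigma^{-1/2}(\hat\mu-\mu)|+|\Sigma^{-1/2}\hat\Sigma\Sigma^{-1/2}-I|+\mathrm{TV}\big(N(\hat\mu,\hat\Sigma),P\big)\le C\,r(d^2).$$

Taking $n\asymp d^2/\epsilon^2$ solves the problem of [DKK+18]. The sample size is optimal, and nothing depends on the condition number of $\Sigma$.

**Theorem 3 (multivariate regression).** Let $x\sim N(0,\Sigma)$ with $\Sigma\succ0$, and let $y\mid x\sim N(B^\top x,\sigma^2I_m)$. Here $B\in\mathbb R^{p\times m}$ and $\sigma>0$ are arbitrary and unknown. Put $D=pm$ if $\Sigma$ is known, and $D=pm+p^2$ otherwise. If $r(D)\le c$, there is an algorithm that, with probability at least $1-\delta$, runs in time $\mathrm{poly}(n,\log(2+|\Sigma^{1/2}B|/\sigma))$ and outputs $\hat B$ with
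$$|\Sigma^{1/2}(\hat B-B)|\le C\sigma\,r(D).$$

This is exactly the rate of regression depth [Gao20, Theorem 4.1] when $\Sigma$ is known or $m\gtrsim p$. There is evidence that the term $p^2$ cannot be removed in general. For $m=1$ and unknown $\Sigma$, efficient SQ algorithms with sample complexity $p^{2-\Omega(1)}$ incur error $\Omega(\sigma\sqrt\epsilon)$ [DKS19].

**Corollary 4.** Theorem 1 applies to each of the following models, with $K$ independent of the dimension. In (a) and (c) we assume the computational access required by Theorem 1.

* (a) Exponential families, on a closed convex subset of the interior of the natural parameter space, whose sufficient statistic satisfies (R2) and $\mathrm{Cov}_\theta(T)\succeq I/K$.
* (b) Ising models $P_\theta(x)\propto\exp(\sum_{i<j}\theta_{ij}x_ix_j)$ on $\{\pm1\}^d$ with $\max_i\sum_{j\ne i}|\theta_{ij}|\le1-\alpha$, for fixed $\alpha>0$.
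* (c) Location families with a known smooth positive density whose Fisher information and central sixth moments are bounded in every direction. The noise may be skewed and heavy-tailed.
* (d) Logistic regression with $N(0,I)$ design and $|\theta|$ bounded by a constant.

**Optimality.** The matching lower bounds are standard. By (R1), parameters at distance $\epsilon/K$ can produce the same contaminated law [CGR18]. Again by (R1), Le Cam's and Assouad's lemmas give the terms $\sqrt{\log(1/\delta)/n}$ and $\sqrt{D/n}$. So, for $\delta$ below an absolute constant, $r(D)$ is the minimax rate of every regular model for which $\Theta$ contains a segment of length $\asymp r(D)$ and a cube of side $\asymp n^{-1/2}$. For the Gaussian lower bound in total variation, see [DMR20].

I have not optimized constants or exponents. The nonparametric, sparse and low-rank problems of [Gao20] are not treated here.

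### 1.3 Method

Filtering algorithms must delete very few inliers, because deleting an $\epsilon$-fraction of a Gaussian can move its covariance by $\epsilon\log(1/\epsilon)$. We instead allow a small *constant* fraction of the inliers' weight to be removed, using the explicit weight $w_M(t)=1/(1+t^\top Mt)$. We cancel the resulting bias by applying the same weight to data simulated from the current fit. The matrix $M$ is any approximate stationary point of
$$M\mapsto\mathbb E_{\rm data}\log(1+t^\top Mt)-\mathbb E_{\rm fit}\log(1+t^\top Mt).$$
Stationarity bounds the outliers' weighted second moment in all directions at once. Since outliers only add mass, Cauchy–Schwarz then bounds their first moment with no logarithmic loss.

Several ingredients have precedents. Second-moment certificates come from [DKK+16, LRV16], and iterative refinement appears in [DKK+18, DKSS21]. Recentring a weighted score under the model is classical [HRRS86]. Stationary points of other nonconvex robust objectives are studied in [CDGS20, ZJS22]. The use of Warren's theorem follows [Gao20].

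## 2. Standard facts

Below, $C$ denotes an absolute constant that may change from line to line.

**(F1)** By Cauchy–Schwarz, $|(P-Q)f|\le H(P,Q)\big(\|f\|_{L^2(P)}+\|f\|_{L^2(Q)}\big)$.

**(F2)** A polynomial $f$ of degree at most two in a Gaussian vector satisfies $\|f\|_6\le5\|f\|_2$, by hypercontractivity. Now consider Gaussians whose means have bounded norm and whose covariance eigenvalues lie between two positive constants. For these, the formulas for the variance and the Kullback–Leibler divergence give
$$\mathrm{Var}(b^\top x+x^\top Ux)\le C(|b|^2+|U|^2),\qquad H^2\le \mathrm{KL}\le C(|\mu-\mu'|^2+|\Sigma-\Sigma'|^2).$$

**(F3)** [War68, GJ95] Suppose that "$x\in A_\xi$" is a Boolean combination of at most two inequalities which, for each fixed $x$, are polynomial of degree at most $k$ in $\xi\in\mathbb R^q$. Then the class $\{A_\xi\}$ has VC dimension at most $C_kq$.

**(F4)** [LLS01] Let $\mathcal A$ have VC dimension at most $\nu$, where $\nu\ge1$. Let $P_N$ be the empirical law of $N$ i.i.d. draws from $P$, and let $\alpha\in(0,1)$ and $\gamma\in(0,1/2]$. If $N\ge C\alpha^{-2}\gamma^{-1}(\nu\log(1/\gamma)+\log(1/\delta))$, then with probability $1-\delta$,
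$$|P_NA-PA|\le\alpha(\gamma+P_NA+PA)\quad\text{for all }A\in\mathcal A.$$
Taking $\gamma=\pi/2$ shows that for each fixed $\pi\in(0,1]$, with probability $1-\delta$,
$$\sup_{A\in\mathcal A:\,PA\le\pi}(P-P_N)A\le C\sqrt{\pi\big(\nu\log(2/\pi)+\log(1/\delta)\big)/N}.\tag{1}$$
If the required $\alpha$ is at least 1, then (1) is trivial.

## 3. The property of the data that we use

Let $\hat P$ be the empirical law of all $n$ points. For $t\in\mathbb R^D$ and $M\succeq0$ define
$$w_M(t)=\frac1{1+t^\top Mt},\qquad \psi_M(t)=w_M(t)\begin{pmatrix}1&t^\top\\ t&tt^\top\end{pmatrix}.$$
Call a statistic $t$ *normalized under $P$* if $P\langle u,t\rangle^6\le1$ for all unit vectors $u$. Say that *$\hat P$ $\eta$-dominates $P$ for $t$* if
$$(\hat P-P)\,\psi_M(t)\succeq-\eta I\quad\text{for all }M\succeq0 .$$

**Lemma 5.** Let $\epsilon\le1/2$. Let $(t_\xi)_{\xi\in\mathbb R^q}$ be $\mathbb R^D$-valued statistics such that, for each $x$, $t_\xi(x)$ is polynomial of degree at most $k$ in $\xi$. Put $\eta=C_k\,r(D+q)$. With probability at least $1-\delta$, whatever the outliers, $\hat P$ $\eta$-dominates $P$ for every $t_\xi$ that is normalized under $P$.

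*Proof.* Let $G$ be a $2\times D$ matrix with independent $N(0,M)$ rows, and let $Z$ be an independent standard exponential variable. Put $V=G/\sqrt{2Z}$. For every $t$,
$$\Pr(|Vt|\le1)=\mathbb E\,e^{-|Gt|^2/2}=w_M(t).$$
Thus, for a unit vector $v\in\mathbb R^{D+1}$, the function $v^\top\psi_M(t_\xi)v$ is a mixture of functions
$$f=\langle v,(1,t_\xi)\rangle^2\,\mathbf 1\{|Vt_\xi|\le1\}.$$
It suffices to show $\hat Pf\ge Pf-\eta$ for all such $f$ with $t_\xi$ normalized.

Normalization gives $\|\langle v,(1,t_\xi)\rangle\|_{L^6(P)}\le\sqrt2$. Hence $Pf\le2$ and $P(f>y)\le8/y^3$. By (F3), applied to the parameters $(\xi,V,v,y)$, the sets $\{f>y\}$ with $y\ge0$ form a class of VC dimension at most $\nu=C_k(D+q)$.

Let $I_0=[0,2)$ and $I_j=[2^j,2^{j+1})$ for $j\ge1$. For $y\in I_j$ we have $P(f>y)\le\pi_j:=\min(1,8^{1-j})$. Apply (1) to the inliers with $\pi=\pi_j$ and failure probability $2^{-j-1}\delta$, and integrate over $y$. With probability $1-\delta$, for all $f$,
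$$(P-P_{n_1})f\le C\sum_{j\ge0}2^j\sqrt{(j+1)8^{-j}}\ \sqrt{\frac{\nu+\log(2/\delta)}{n}} .$$
The series converges. Finally, $f\ge0$ gives $\hat Pf\ge(1-\epsilon)P_{n_1}f$, and $\epsilon Pf\le2\epsilon$. ∎

The last line is where we use that no inliers are deleted.

## 4. Comparing the data with a fitted model

In this section $\hat P$, $P$ and $F$ are laws on $\mathbb R^D$, and $t$ is the identity map. Later they will be the laws of a statistic. Passing to the law of a statistic does not increase Hellinger distance.

Fix $\tau\in(0,1/2]$ and let
$$\mathcal M=\{M=(\tau/D)I+N:\ N\succeq0,\ \operatorname{tr}N=\tau\}.$$

**Algorithm Compare$(\hat P,F,\tau)$.**

1. Draw enough samples from $F$ that their empirical law $\hat F$ satisfies $\sup_{M\in\mathcal M}\|(\hat F-F)\psi_M\|\le1/n$.
2. Start at any $M\in\mathcal M$ and repeat the following Frank–Wolfe step. Put $\Gamma=(\hat P-\hat F)[w_M\,tt^\top]$, and let $u$ be a unit eigenvector for its largest eigenvalue. Stop if
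$$\tau\lambda_{\max}(\Gamma)\le\langle N,\Gamma\rangle+1/n.\tag{2}$$
Otherwise replace $N$ by $N+(\tau uu^\top-N)/(nD^2)$.
3. Output $\hat g=(\hat P-\hat F)[w_M\,t]$.

**Cost of Step 1.** Put $L=D/\tau$. On $\mathcal M$ we have $w_M(t)(1+|t|^2)\le L$. Hence, for all $t$,
$$\|\psi_M(t)\|\le L,\qquad \|\psi_M(t)-\psi_{M'}(t)\|\le L^2\|M-M'\|.$$
Take a $1/(4nL^2)$-net of $\mathcal M$, of size $\exp(O(D^2\log(nL)))$, and apply Hoeffding's inequality to each entry. This shows that $\mathrm{poly}(n,L,\log(1/\delta'))$ samples suffice, except with probability $\delta'$.

Every call uses fresh samples. We choose $\delta'$ so that all simulation steps of an algorithm succeed together with probability at least $1-e^{-n}$. The hypothesis $r\le c$ of our theorems implies $e^{-n}\le\delta/2$. From now on we assume that these steps succeed.

**Cost of Step 2.** The matrix $\Gamma$ is the gradient of $\Phi(M)=(\hat P-\hat F)\log(1+t^\top Mt)$. For $E=\tau uu^\top-N$ we have $|w_M\,t^\top Et|\le D$ throughout $\mathcal M$. So the second derivative of $\Phi$ along $E$ is at most $D^2$ in absolute value.

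If (2) fails, then $\langle\Gamma,E\rangle>1/n$, and the step increases $\Phi$ by at least $1/(2n^2D^2)$. For fixed $t$, the quantity $1+t^\top Mt$ varies over $\mathcal M$ by a factor of at most $1+D$. So $\Phi$ varies by at most $2\log(1+D)$, and there are at most $4n^2D^2\log(1+D)$ steps.

**Lemma 6 (key lemma).** Suppose $t$ is normalized under both $P$ and $F$, and $\hat P$ $\eta$-dominates $P$ for $t$, where $\eta\ge1/n$. Let $h\ge H(P,F)$. Then
$$|\hat g-(P-F)t|\le7\big(\sqrt\tau\,h+\tau^{-3/2}\eta\big).$$

*Proof.* Let $M$ be the final matrix, and put
$$A=(\hat P-P)\psi_M,\qquad W=(\hat P-\hat F)\psi_M,\qquad a=2\eta+4h.$$
Index the blocks by $0$ for the scalar coordinate and $1$ for the rest. Then $W_{11}=\Gamma$ and $W_{10}=\hat g$.

For a unit vector $v$, the function $v^\top\psi_Mv$ has $L^2$ norm at most 2 under both $P$ and $F$. So (F1) and Step 1 give $\|W-A\|\le4h+\eta$. Since $A\succeq-\eta I$, we get $W\succeq-aI$.

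The identity $w_M(t)(1+t^\top Mt)=1$ gives
$$A_{00}+\langle M,A_{11}\rangle=0,\qquad W_{00}+\langle M,\Gamma\rangle=0.$$
The first equation yields $A_{00}\le\eta\operatorname{tr}M=2\tau\eta\le\eta$. The second yields
$$\langle N,\Gamma\rangle=-W_{00}-(\tau/D)\operatorname{tr}\Gamma\le(1+\tau)a.$$
By (2) and $1/n\le a/2$, it follows that $\lambda_{\max}(\Gamma)\le2a/\tau$. Therefore
$$A_{11}+\eta I\preceq\Gamma+aI\preceq(3a/\tau)I.\tag{3}$$
Because $A+\eta I$ is positive semidefinite, Cauchy–Schwarz gives
$$|A_{10}|^2\le(A_{00}+\eta)\,\|A_{11}+\eta I\|\le6\eta a/\tau.\tag{4}$$

It remains to bound the bias caused by the weight. We have $(1-w_M)^2\le 1-w_M\le t^\top Mt$. Diagonalizing $M$ and using normalization, we get for every unit vector $u$
$$P\big[(1-w_M)^2\langle u,t\rangle^2\big]\le\operatorname{tr}M=2\tau.\tag{5}$$
The same holds under $F$. By (F1), $|(P-F)[(1-w_M)t]|\le3\sqrt\tau\,h$.

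Now write
$$\hat g-(P-F)t=A_{10}-(P-F)[(1-w_M)t]+(F-\hat F)[w_Mt].$$
The norm of the right side is at most
$$\sqrt{12\eta^2/\tau+24\eta h/\tau}+3\sqrt\tau\,h+\eta.$$
The claim follows from $2\sqrt{\eta h/\tau}\le\sqrt\tau\,h+\tau^{-3/2}\eta$. ∎

For small constant $\tau$, the error is thus $O(\eta)$ plus a small multiple of the distance between the fit and the truth. Iterating will remove the second contribution.

## 5. Proofs of Theorem 1 and Corollary 4

**The mean map is Lipschitz.** Let $\Delta=|\bar T(\theta)-\bar T(\theta')|$ and $h=H(P_\theta,P_{\theta'})$. Applying (F1) to $\langle u,T-\bar T(\theta)\rangle$ gives $\Delta\le h(2K+\Delta)$. Apply this on ever finer subdivisions of the segment from $\theta$ to $\theta'$ and use (R1). We obtain
$$|\bar T(\theta)-\bar T(\theta')|\le2K^2|\theta-\theta'|.\tag{6}$$

Put $\beta=1/(4K^5)$ and $\kappa=\beta/(4K)$. Expanding the square and using (R3) and (6) gives
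$$\big|\theta+\beta(\bar T(\theta^*)-\bar T(\theta))-\theta^*\big|\le\sqrt{1-\beta/K}\,|\theta-\theta^*|\le(1-2\kappa)|\theta-\theta^*|.\tag{7}$$
Choose $\tau=1/\mathrm{poly}(K)$, and then $C_*=\mathrm{poly}(K)$, so that
$$7\beta\big(6K^3\sqrt\tau+4K^2\tau^{-3/2}/C_*\big)+1/C_*\le\kappa.\tag{8}$$

**The algorithm.** Put $R_j=(1-\kappa)^jR$, $s_j=4K^2\max(1,R_j)$ and $J=\lceil\kappa^{-1}\log(nR)\rceil$. For $j=0,\dots,J-1$:

1. Find $c_j$ with $|c_j-\bar T(\theta_j)|\le1$, using a coordinatewise median of means of samples from $P_{\theta_j}$.
2. Run Compare on the statistic $t_j=(T-c_j)/s_j$ with reference law $P_{\theta_j}$. Call the output $\hat g_j$.
3. Let $\theta_{j+1}\in\Theta$ be within $1/n$ of the projection of $\theta_j+\beta s_j\hat g_j$ onto $\Theta$.

**Analysis.** Apply Lemma 5 to the family $aT-c$, $(a,c)\in\mathbb R^{D+1}$. If $c_K$ is small enough, then with probability $1-\delta/2$ the following holds with $\eta=Cr(D)$.

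> **(★)** We have $1/n\le\eta\le1/C_*$, and $\hat P$ $\eta$-dominates $P$ for every statistic $(T-c)/s$ that is normalized under $P$.

We use nothing else about the data. Put $e_j=|\theta_j-\theta^*|$ and $b_j=\max(R_j,C_*\eta)$. We prove $e_j\le b_j$ by induction. The case $j=0$ holds by assumption.

Suppose $e_j\le b_j$, so that $e_j\le\max(1,R_j)$. By (R2) and (6), for unit $u$ the $L^6$ norm of $\langle u,T-c_j\rangle$ is at most $K+1+2K^2e_j\le s_j$ under both $P_{\theta_j}$ and $P_{\theta^*}$. Hence Lemma 6 applies to $t_j$ with $h=\min(Kb_j,\sqrt2)$. The definitions give
$$s_jh\le6K^3b_j,\qquad s_j\eta\le4K^2b_j/C_*,\qquad 1/n\le b_j/C_*.$$
So Lemma 6 and (8) yield
$$\beta\,\big|s_j\hat g_j-(\bar T(\theta^*)-\bar T(\theta_j))\big|+1/n\le\kappa b_j.$$
Projection onto $\Theta$ does not increase the distance to $\theta^*$. Together with (7), this gives $e_{j+1}\le(1-\kappa)b_j\le b_{j+1}$.

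Since $R_J\le1/n$, we conclude that $e_J\le C_*\eta$. This proves Theorem 1. ∎

**Proof of Corollary 4.** In each model, a bound $\mathcal I(\theta)\preceq K^2I$ on the Fisher information implies (R1). Indeed, along a segment in $\Theta$ the square root of the density moves in $L^2$ with speed $\frac12(\dot\theta^\top\mathcal I\dot\theta)^{1/2}$. Likewise, $\nabla\bar T\succeq I/K$ implies (R3).

(a) Here $\mathcal I=\nabla\bar T=\mathrm{Cov}_\theta(T)$, which is at most $K^2I$ by (R2).

(b) Take $T=(x_ix_j)_{i<j}$. It is proved in [DKSS21], in verifying Condition 1.7 there, that $\mathrm{Cov}_\theta(T)\succeq c_\alpha I$ and
$$P_\theta(|\langle u,T-\bar T(\theta)\rangle|>s)\le2e^{-c_\alpha s}$$
for all unit $u$ and $s>0$. So (a) applies, with $R=d$. Projection is a convex quadratic program. Glauber dynamics samples to total variation error $\gamma$ in $O_\alpha(d\log(d/\gamma))$ steps, and we take $\gamma$ exponentially small.

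(c) Take $T(x)=x$, so that $\nabla\bar T=I$.

(d) With $y\in\{0,1\}$, take $T=yx$. Then (R2) is immediate. If $\ell$ is the logistic function, then $\mathcal I=\nabla\bar T=\mathbb E[\ell'(\theta^\top x)xx^\top]$. Its eigenvalues are $\mathbb E\,\ell'(|\theta|g)$ and $\mathbb E[\ell'(|\theta|g)g^2]$, where $g\sim N(0,1)$. Both lie between positive constants. ∎

## 6. Proof of Theorem 2

We first find coordinates in which $P$ is within a constant distance of $N(0,I)$. For this we use a version of the covariance filter of [DKK+16]. Lemma 6 lets us analyze it with $n=O(d^2)$ samples.

Let $z=(1,x)\in\mathbb R^{d+1}$, and put
$$S=P[zz^\top],\qquad \phi=S^{-1/2}zz^\top S^{-1/2}-I.$$
Under $P$, the vector $S^{-1/2}z$ is an orthogonal image of $(1,g)$ with $g\sim N(0,I)$. Hence $P\phi=0$ and $P\langle U,\phi\rangle^2\le2|U|^2$. By (F2), $t=\phi/8$ is normalized.

**Step 1: good weights exist.** Let $\tau$ be a small absolute constant, fixed below. By Lemma 5, if $c$ is small then with probability $1-\delta/4$, $\hat P$ $\eta$-dominates $P$ for $t$, with $1/n\le\eta\le\tau$.

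For the analysis only, consider a successful run of Compare on $t$ with $F=P$, so that $h=0$ and $a=2\eta$. Let $v=w_M(t)$ be the resulting weights on the data points. We have $A_{00}\ge-\eta$ and $P[1-w_M]\le2\tau$. Together with (3), (4) and (5), these give
$$\hat P[1-v]\le3\tau,\qquad \hat P[v\langle U,\phi\rangle^2]\le C|U|^2,\qquad|\hat P[v\phi]|\le C\sqrt\tau.\tag{9}$$
The constants here and in Step 2 do not depend on $\tau$.

**Step 2: the filter.** Start with weights $u\equiv1$ on the data points. Given $u$, compute
$$S_u=\frac{\hat P[u\,zz^\top]}{\hat Pu},\qquad\phi_u=S_u^{-1/2}zz^\top S_u^{-1/2}-I,\qquad\lambda=\max_{|U|=1}\hat P[u\langle U,\phi_u\rangle^2].$$
Computing $\lambda$ is an eigenvalue problem. Stop if $\lambda\le\lambda_0$, a constant fixed below. Otherwise let $q=\langle U,\phi_u\rangle^2$ for the maximizing $U$. Replace $u$ by $u(1-q/q_{\max})$, where $q_{\max}$ is the maximum of $q$ over the support of $u$. Each step sets a new weight to zero, so there are at most $n$ steps.

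We claim that throughout the process
$$\hat P[v(1-u)]\le\tfrac12\hat P[1-u].\tag{10}$$
This holds initially. Suppose it holds for the current $u$. Then
$$\hat P[v(1-u)]\le\hat P[(1-v)(1-u)]\le3\tau,$$
so $\hat P[uv]\ge1-6\tau$. By (9) and Cauchy–Schwarz, $|\hat P[uv\phi]|\le C\sqrt\tau$. For small $\tau$ it follows that
$$S^{-1/2}S_uS^{-1/2}\succeq\hat P[uv(I+\phi)]\succeq I/2.$$
Thus $S_u$ is invertible, and $L=S_u^{-1/2}S^{1/2}$ satisfies $\|L\|^2\le2$.

Put $E=LL^\top-I$, so that $\phi_u=L\phi L^\top+E$. By the definition of $S_u$,
$$0=\hat P[u\phi_u]=\hat P[uv]\,E+L\,\hat P[uv\phi]\,L^\top+\hat P[u(1-v)\phi_u].$$
The last term has norm at most $\sqrt{3\tau\lambda}$, by Cauchy–Schwarz. Therefore
$$|E|\le C\sqrt\tau\,(1+\sqrt\lambda).\tag{11}$$
Combining (9) and (11), we get for an absolute constant $C_1$
$$\hat P[uvq]\le2\hat P[v\langle L^\top UL,\phi\rangle^2]+2|E|^2\le C_1(1+\tau\lambda).$$
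Take $\lambda_0=4C_1$ and $\tau\le1/(4C_1)$. If $\lambda>\lambda_0$, then $\hat P[uvq]\le\lambda/2=\frac12\hat P[uq]$. So the update preserves (10).

At termination $\lambda\le\lambda_0$. For small enough $\tau$, (11) then gives $|E|\le1/4$.

**Step 3: reduction to Theorem 1.** Apply the affine map that gives the $u$-weighted data mean zero and identity covariance. It acts on $z$ by a matrix $Y$ with $YS_uY^\top=I$. Thus $Y=OS_u^{-1/2}$ for an orthogonal $O$, and $|YSY^\top-I|=|E|\le1/4$.

In the new coordinates, $P$ therefore belongs to the Gaussian model parametrized by
$$\theta=(\mu,\ \Sigma+\mu\mu^\top)\in\Theta:=\{\theta:|\theta-(0,I)|\le1/4\},$$
where the second component ranges over symmetric matrices. On $\Theta$ we have $I/2\preceq\Sigma\preceq2I$, and $\theta\mapsto(\mu,\Sigma)$ is $C$-Lipschitz. Take $T=(x,xx^\top)$, so that $\bar T(\theta)=\theta$. By (F2), the model is $K$-regular for an absolute constant $K$.

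The new coordinates depend on the data. However, in the original coordinates every statistic in (★) has the form $aT(Gx+b)-c$. This is a polynomial of degree three in the $O(d^2)$ parameters $(a,G,b,c)$. By Lemma 5, with probability $1-\delta/4$, (★) holds with $\eta=Cr(d^2)$ for all affine changes of coordinates simultaneously.

Section 5, with $\theta_0=(0,I)$ and $R=1$, now gives $|\hat\theta-\theta^*|\le Cr(d^2)$. By the Lipschitz bound and (R1), this bounds the three losses of Theorem 2 in the new coordinates. All three losses are affine invariant. ∎

## 7. Proof of Theorem 3

If $\Sigma$ is known, whiten $x$ so that $\Sigma=I$. Otherwise apply Theorem 2 to the covariates and replace $x$ by $\hat\Sigma^{-1/2}x$. The loss is unchanged, and in both cases we may assume $|\Sigma-I|\le1/4$.

In the original coordinates, every statistic passed to Compare below is obtained by scaling and shifting some of the blocks
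$$Gx\,(y-B'^\top x)^\top,\qquad|y-B'^\top x|^2,\qquad Gxx^\top G^\top.$$
If $\Sigma$ is known, then $G$ is fixed and the third block is absent. In both cases these are polynomial families of bounded degree with $O(D)$ parameters. By Lemma 5, we may assume $\eta$-domination for all their normalized members, with $\eta=Cr(D)$. We use a bounded number of events concerning the data, and give each failure probability $\delta/C$.

**Step 1: residual scale.** For a candidate $B'$ put $\zeta=y-B'^\top x$, and define
$$\rho(B')^2=\frac{P|\zeta|^2}m=\sigma^2+\frac{|\Sigma^{1/2}(B-B')|^2}m,\qquad\hat\rho(B')=\frac7{\sqrt m}\operatorname{median}_i|\zeta_i|.$$
Under $P$, the variable $X=|\zeta|^2/(m\rho^2)$ is a convex combination of independent $\chi_1^2$ variables. By Markov's inequality, $P(X>4)\le1/4$. Also $Pe^{-sX}\le(2s)^{-1/2}$ for $s>0$, and taking $s=49/2$ gives $P(X\le1/49)\le\sqrt e/7<1/4$.

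By (F3), these events and their complements form classes of VC dimension $O(pm)$. By (1) with $\pi=1$, if $c$ is small then both events have $\hat P$-probability below $1/2$ for every $B'$. Therefore
$$\rho(B')\le\hat\rho(B')\le14\rho(B')\quad\text{for all }B'.\tag{12}$$

**Step 2: a coarse estimate.** This step is robust gradient descent, as in [PSBR20]. Put $B_0=0$ and $b_j=2^{1-j}\sqrt m\,\hat\rho(0)$. We maintain $|B-B_j|\le b_j$, which holds for $j=0$ by (12). Stop as soon as $b_j\le\hat\rho(B_j)/100$.

If we have not stopped, then $\sigma<100b_j$. By (F2), the statistic
$$t=\frac{x(y-B_j^\top x)^\top}{C_2b_j}$$
is then normalized under $P$, for a suitable absolute constant $C_2$. Its mean is $\Sigma(B-B_j)/(C_2b_j)$.

Run Compare on $t$, with $F$ the point mass at $0$. Apply Lemma 6 with $h=\sqrt2$, choosing first $\tau$ and then $c$ small. This gives $|\hat g-Pt|\le1/(4C_2)$. Set $B_{j+1}=B_j+C_2b_j\hat g$. Then
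$$|B-B_{j+1}|\le\|I-\Sigma\|\,b_j+b_j/4\le b_{j+1}.$$

The loop stops no later than when $b_j\le\sigma/100$, which takes $O(\log(2m+|B|/\sigma))$ steps. At termination, $\hat\rho=\hat\rho(B_j)$ satisfies
$$\sigma\le\hat\rho\le14(\sigma+2b_j)\le14\sigma+0.28\hat\rho,$$
so $\hat\rho\le20\sigma$. Replace $y$ by $(y-B_j^\top x)/\hat\rho$. In the new model,
$$|B|\le1/100,\qquad1/20\le\sigma\le1.$$

**Step 3: reduction to Theorem 1.** Take $T=(xy^\top,\ |y|^2/\sqrt m,\ xx^\top)$, and parametrize the model by $\theta=\bar T=(\Lambda,\omega,\Sigma)$. If $\Sigma=I$ is known, omit the last component. The original parameters are recovered by
$$B=\Sigma^{-1}\Lambda,\qquad\sqrt m\,\sigma^2=\omega-\operatorname{tr}(\Lambda^\top\Sigma^{-1}\Lambda)/\sqrt m.$$
The true parameter lies in the convex set
$$\Theta=\{|\Lambda|\le1/80,\quad 1/400\le\omega/\sqrt m\le2,\quad|\Sigma-I|\le1/4\}.$$
This set is a product of balls and an interval, and has diameter $O(\sqrt m)$.

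On $\Theta$ we have $|B|\le1/60$ and $1/500\le\sigma^2\le2$. So the covariance of the Gaussian vector $(x,y)$,
$$\begin{pmatrix}\Sigma&\Lambda\\ \Lambda^\top&\Lambda^\top\Sigma^{-1}\Lambda+\sigma^2I_m\end{pmatrix},$$
has eigenvalues between positive absolute constants. It is also a $C$-Lipschitz function of $\theta$ in Frobenius norm, because $\sqrt m\,\sigma^2$ and $\Lambda^\top\Sigma^{-1}\Lambda$ are. For a unit vector $u$, the function $\langle u,T\rangle$ is a quadratic form in $(x,y)$ whose matrix has Frobenius norm at most 1. Thus (F2) gives (R1) and (R2) with an absolute constant $K$, and (R3) is immediate.

Condition (★) holds by the discussion at the start of this section. Section 5 therefore gives $|\hat\theta-\theta^*|\le Cr(D)$. Since $B$ is a $C$-Lipschitz function of $\theta$, undoing the transformations yields
$$|\Sigma^{1/2}(\hat B-B)|\le C\hat\rho\,r(D)\le20C\sigma\,r(D).\qquad∎$$
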